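\documentclass[11pt,a4paper,twoside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{thm}{\bfseries Theorem}[section]
\newtheorem{lem}[thm]{\bfseries Lemma}
\newtheorem{prop}[thm]{\bfseries Proposition}
\newtheorem{cor}[thm]{\bfseries Corollary}
\newtheorem{df}[thm]{\bfseries Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{\bfseries Example}
\newtheorem{nota}[thm]{\bfseries Notation}
\newtheorem{rem}[thm]{\bfseries Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\Lf}{\mbox{\pounds}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lcm}{lcm}

\begin{document}
\title[Linear independence of $1$, $Z(3)$, $Z(5)$]{Finite polylogarithms and the linear independence of $1$, $Z(3)$, $Z(5)$}
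\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $1$ and the finite zeta values $Z(3)$, $Z(5)$ of Kaneko and Zagier are linearly independent over $\Q$. In particular, a positive proportion of the primes $p$ do not divide the Bernoulli number $B_{p-5}$. The proof compares a combination of digamma functions with a finite analogue, whose Taylor coefficients are special values of finite polylogarithms.
\end{abstract}
\maketitle
\tableofcontents

\part*{Introduction and Motivation}

In their work on finite multiple zeta values \cite{KZ}, Kaneko and Zagier proposed the collection of residues
$$Z(k)=\Big(\frac{B_{p-k}}{k}\bmod p\Big)_p\,,\qquad k\geqslant 3\ \text{odd},$$
taken up to finitely many primes $p$, as a counterpart of the real number $\zeta(k)$. Up to a non-zero rational factor, $Z(k)$ is the value at $-1$ of the finite polylogarithm $\Lf_k$ of Elbaz-Vincent and Gangl \cite{EVG}.

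The $Z(k)$ are expected to be algebraically independent, but even $Z(k)\neq0$ is a difficult assertion. It says that infinitely many primes $p$ do not divide $B_{p-k}$. This would follow from the infinitude of regular primes, and it is recorded as a conjecture by Seki \cite[Conjecture 3.1]{Seki}. In April 2026 no case of it was known \cite{MS}. Since then, Matsusaka \cite{Mat} has proved that at least one of $Z(3)$ and $Z(5)$ is non-zero, and it has been shown in \cite{NW} that $Z(3)\neq0$, i.e.\ that there are infinitely many non-Wolstenholme primes. Neither statement decides the case $k=5$, which to our knowledge has remained open.

We settle this case in a stronger form: {\it every non-trivial linear relation with rational coefficients between $1$, $B_{p-3}$ and $B_{p-5}$ fails modulo $p$ for a positive proportion of the primes $p$.} Thus $1$, $Z(3)$, $Z(5)$ are linearly independent, and the conjectural description of the $\Q$-linear relations between finite multiple zeta values is correct up to weight $5$.

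Our argument has a parallel in \cite{EVG}. The {\sl differential} of a polylogarithm has a counterpart in characteristic $p$, which is a polynomial of degree less than $p$ and which obeys the functional equations of the differential. These equations do not depend on $p$, so a single identity in characteristic $0$ speaks about all primes at once. We consider the differential of the logarithm of a quotient of gamma functions, and we argue in the opposite direction, from all primes back to characteristic $0$.

The differential in question is a combination $\psi$ of four digamma functions. Its finite counterpart $\Theta_p$ is a rational function with only about $p/6$ poles, and the Taylor coefficients of $\Theta_p$ are multiples of the $\Lf_k(-1)$. A linear relation between $1$, $B_{p-3}$ and $B_{p-5}$ leaves two unknown constants in the first six terms of this Taylor series. We eliminate them by forming an interpolation determinant for three functions, one of which is $\psi$. The determinant is a non-zero rational number of controlled size, and each prime in a long range which satisfies the relation divides it to a high power. The scheme is the following.

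\medskip
\centerline{\small\bf From a functional equation to a statement on almost all primes}
$$\begin{array}{ccc}
\fbox{quotient of gamma functions}&&\fbox{values $\Lf_k(-1)$}\\[6pt]
\Big\downarrow{\scriptstyle\ d\log}&&\Big\uparrow{\scriptstyle\ \text{Taylor coefficients}}\\[6pt]
\fbox{$\psi$, in characteristic $0$}&\xrightarrow{\ \text{same functional equation}\ }&\fbox{$\Theta_p$, in characteristic $p$}\\[6pt]
\Big\downarrow{\scriptstyle\ \text{interpolation}}&&\Big\downarrow{\scriptstyle\ \text{few poles}}\\[6pt]
\fbox{$\Delta_n\in\Q^\times$ is not large}&\xleftrightarrow{\ \text{product formula}\ }&\fbox{a high power of $p$ divides $\Delta_n$}
\end{array}$$

Several ingredients come from elsewhere. Interpolation determinants were introduced into transcendence theory by Laurent \cite{Lau}. The idea of estimating a large determinant of harmonic sums one residue class at a time comes from Fauzan's proof of the irrationality of $\zeta(5)$ \cite{Fau}; for subsequent work on real zeta values see \cite{FLSZ,Lai}. Our zero estimate is a version of Shidlovskii's lemma \cite{Shi} for a difference equation, and a difference equation serves a similar purpose in \cite[\S5]{FLSZ}. The congruence which expresses $B_{p-k}$ as a sum over the short interval $(p/4,p/3)$ goes back to Vandiver (cf.~\cite[\S3]{Seki}). For relations which do not involve $B_{p-5}$ our theorem overlaps with \cite{NW}. We include them for completeness and claim no priority there.

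\medskip
The paper has three parts.\\
Part I recalls the finite zeta values and introduces $\psi$ and $\Theta_p$.\\
Part II states the main theorem (Theorem \ref{main}) and its corollaries, constructs the determinant, and deduces the theorem from three propositions about it.\\
Part III contains the remaining proofs. Apart from the prime number theorem and standard facts on Bernoulli polynomials, the proof of Theorem \ref{main} is self-contained.

\part{Preliminary Background}

\section{Finite polylogarithms and finite zeta values}

Let $\A=\prod_p\F_p\big/\bigoplus_p\F_p$, the product and the sum being over all primes. This is a reduced $\Q$-algebra.

\begin{df}
The {\rm finite $k$-logarithm} is $\Lf_k(T)=\sum_{t=1}^{p-1}T^t/t^k\in\F_p[T]$. For odd $k\geqslant3$ and $p\geqslant k+2$ we put $Z_p(k)=B_{p-k}/k\in\F_p$, and we write $Z(k)=(Z_p(k))_p\in\A$.
\end{df}

The special values computed in \cite[\S4.2]{EVG} give
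\begin{equation}\label{special}
\Lf_k(-1)=(2^{2-k}-2)\,Z_p(k).
\end{equation}

The {\sl finite multiple zeta values} of weight $w=k_1+\dots+k_r$ are the elements
$$\zeta_\A(k_1,\dots,k_r)=\Big(\sum_{0<t_1<\dots<t_r<p}t_1^{-k_1}\cdots t_r^{-k_r}\bmod p\Big)_p\in\A .$$
Let $\ZZ_w$ be their $\Q$-span. One has $\ZZ_w\ZZ_{w'}\subset\ZZ_{w+w'}$, and by work of Hoffman \cite{Hof} and Zhao \cite{Zhao}
\begin{equation}\label{low}
\ZZ_0=\Q,\qquad \ZZ_1=\ZZ_2=\ZZ_4=0,\qquad \ZZ_3=\Q\,Z(3),\qquad \ZZ_5=\Q\,Z(5).
\end{equation}
For instance $\zeta_\A(1,4)=5Z(5)$. Kaneko and Zagier conjecture that the sum of the $\ZZ_w$ is direct, and the dimensions they predict for $w=0,\dots,5$ are $1,0,0,1,0,1$.

\section{A digamma function and its finite analogue}

\subsection{The function in characteristic $0$}
We only need functions through their formal expansions at the integers.

\begin{df}
The ring of {\rm germs} is $\G=\prod_{j\in\Z}\Q[[x]]$. The {\rm shift} is the automorphism $\sigma$ of $\G$ given by $(\sigma F)_j=F_{j+1}$.
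\end{df}

A rational function $G(z)$ without poles at the integers is identified with the germ $(G(j+x))_j$, so that $\sigma G=G(z+1)$. A polynomial in $x$ gives a germ which is independent of $j$, and hence fixed by $\sigma$. Put
$$\delta(z)=\frac1{z+\frac14}+\frac1{z+\frac34}-\frac1{z+\frac13}-\frac1{z+\frac23}\,.$$

\begin{df}
We denote by $\psi\in\G$ the solution of
\begin{equation}\label{fe0}
\sigma\psi-\psi=\delta,\qquad \psi_0=0 .
\end{equation}
\end{df}

For $r\in\Q$ let $\varepsilon(r)$ be $1$ if $r$ has denominator exactly $4$, be $-1$ if it has denominator exactly $3$, and be $0$ otherwise. Then
\begin{equation}\label{psi}
\psi_j(x)=\sum_{0<r<|j|}\frac{\varepsilon(r)}{r\pm x}\,,
\end{equation}
where $\pm$ is the sign of $j$.

\begin{rem}
Let $\Psi$ be the logarithmic derivative of
$\Gamma(z+\frac14)\Gamma(z+\frac34)\big/\Gamma(z+\frac13)\Gamma(z+\frac23)$. Then $\psi_j(x)=\Psi(j+x)-\Psi(x)$. So $\psi$ is $\Psi$ with its transcendental constants removed.
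\end{rem}

\subsection{The function in characteristic $p$}
Let $p\geqslant7$, and let $I_p$ be the set of integers $t$ with $p/4<t<p/3$.

\begin{df}
The {\rm finite analogue} of $\psi$ is
$$\Theta_p(z)=\sum_{t\in I_p}\Big(\frac1{z-t}-\frac1{z+t}\Big)\in\F_p(z).$$
\end{df}

Let $\bar\psi_j\in\F_p(x)$ be obtained by reducing each term of (\ref{psi}) modulo $p$. It may have a pole at $x=0$. The next proposition is proved in \S\ref{elementary}.

\begin{prop}\label{theta} {\rm (Functional equation and expansion of $\Theta_p$)}
\begin{enumerate}
\item One has $\Theta_p(z+1)-\Theta_p(z)=\delta(z)$. Hence $\Theta_p(j+x)=\Theta_p(x)+\bar\psi_j(x)$ for all $j\in\Z$.
\item In $\F_p[[x]]$ one has
$$\Theta_p(x)\equiv\Theta_p(0)-30\,Z_p(3)\,x^2-750\,Z_p(5)\,x^4\pmod{x^6}.$$
\end{enumerate}
\end{prop}

\begin{ex}
For $p=37$ we have $I_p=\{10,11,12\}$, and $10^{-5}+11^{-5}+12^{-5}\equiv10+11+16\equiv0$. This recovers the classical fact that $37$ divides $B_{32}=B_{p-5}$.
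\end{ex}

\part{The Results}

\section{Linear independence and its consequences}

By the lower density of a set of primes we mean the lower limit, as $X\to\infty$, of the proportion of the primes $p\leqslant X$ which belong to it.

\begin{thm}\label{main}
Let $a_0,a_3,a_5$ be integers, not all zero. The primes $p$ for which
$$a_0+a_3Z_p(3)+a_5Z_p(5)\neq0\quad\text{in }\F_p$$
have lower density at least $1/200$.
\end{thm}

Together with (\ref{special}) this gives at once

\begin{cor}
The elements $1,Z(3),Z(5)$ of $\A$ are linearly independent over $\Q$, and so are $1,\Lf_3(-1),\Lf_5(-1)$. The primes $p$ which do not divide $B_{p-5}$ have positive lower density.
\end{cor}

\begin{cor}
The sum $\ZZ_0+\dots+\ZZ_5$ is direct, and its terms have the dimensions predicted by Kaneko and Zagier. Moreover $\ZZ_w\neq0$ whenever $5$ divides $w$.
\end{cor}
\begin{proof}
The first assertion follows from (\ref{low}). For the second, $Z(5)^m\in\ZZ_{5m}$ is non-zero because $\A$ is reduced.
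\end{proof}

\begin{cor}
Let $\omega$ be the Teichm\"uller character. For a set of primes of positive lower density, the $p$-adic zeta value $\zeta_p(5)=L_p(5,\omega^{-4})$ is a unit, and the $\omega^5$-component of the $p$-part of the class group of $\Q(\mu_p)$ is trivial.
\end{cor}
\begin{proof}
For $p\geqslant7$ one has $\zeta_p(5)\equiv Z_p(5)\pmod p$ by \cite[Theorem 5.11 and Corollary 5.13]{Wash}. By Herbrand's theorem \cite[Theorem 6.17]{Wash}, the component in question can be non-trivial only if $p$ divides $B_{p-5}$.
\end{proof}

\section{From a relation modulo $p$ to a determinant}

\subsection{Three functions}
Theorem \ref{main} is trivial if $a_3=a_5=0$, so we exclude this case. We fix $(a_0,a_3,a_5)$, and we let $\PP$ be the set of primes $p\geqslant7$ with $a_0+a_3Z_p(3)+a_5Z_p(5)=0$. Implied constants depend only on $(a_0,a_3,a_5)$.

\begin{nota}\label{cases}
We define an integer $a\neq0$, polynomials $\varpi,\rho\in\frac1a\Z[x]$ and integers $q,\mu$ by the following table.
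$$\renewcommand{\arraystretch}{1.4}
\begin{array}{l|c|c|c|c|c}
&a&\varpi&\rho&q&\mu\\\hline
\text{Case I }(a_5\neq0)&a_5&x^2-25\frac{a_3}{a_5}x^4&750\frac{a_0}{a_5}x^4&2&3\\
\text{Case II }(a_5=0)&a_3&x^4&30\frac{a_0}{a_3}x^2&4&4
\end{array}$$
Thus $q$ is the order of $\varpi$ at $x=0$. We consider the three germs
$$\phi_0=1,\qquad \phi_1=\varpi,\qquad \phi_2=\psi+\rho .$$
They satisfy $\sigma\phi_0=\phi_0$, $\sigma\phi_1=\phi_1$ and $\sigma\phi_2=\phi_2+\delta$.
\end{nota}

The relation enters the proof only through the following lemma.\begin{lem}\label{relation}
Let $p\in\PP$ with $p\nmid a$. There are integers $\kappa,\xi$ such that, for all $j\in\Z$,
$$\big(\kappa+\xi\varpi(x)+\rho(x)+\bar\psi_j(x)\big)-\Theta_p(j+x)\in x^6\,\F_p[[x]].$$
\end{lem}
\begin{proof}
Take $\kappa\equiv\Theta_p(0)$. Take $\xi\equiv-30Z_p(3)$ in Case I and $\xi\equiv-750Z_p(5)$ in Case II. The relation gives $\xi\varpi+\rho\equiv-30Z_p(3)x^2-750Z_p(5)x^4$. Now apply Proposition \ref{theta}.
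\end{proof}

\subsection{The determinant}
Let $n$ be a large integer, and put $N=4n$ and $M=\mu n$. We call the integers $j$ with $|j|\leqslant N$ {\sl nodes}, and we set
$$b_j=\begin{cases}2&\text{if }|j|\leqslant M,\\ 1&\text{if }M<|j|\leqslant N,\\0&\text{otherwise,}\end{cases}
\qquad h=\sum_jb_j=(8+2\mu)n+2,\qquad V=\prod_{j<k}(k-j)^{b_jb_k}.$$
The {\sl jet} of a germ $F$ is the vector in $\Q^{3h}$ whose entries are the coefficients of $x^l$ in $F_j$, for $j$ a node and $0\leqslant l<3b_j$. Note that $3b_j\leqslant6$, which is the precision available in Lemma \ref{relation}.

\begin{prop}\label{nonzero} {\rm (Non-vanishing)}
There are integers $h_0,h_1,h_2$ between $h-6$ and $h+12$, with sum $3h$, such that the jets of the germs
$$z^i\phi_\nu\qquad(\nu=0,1,2;\ \ 0\leqslant i<h_\nu)$$
form a basis of $\Q^{3h}$.
\end{prop}

\begin{df}
Let $\D_n$ be the determinant which has these jets as columns, and put $\Delta_n=\D_n/V^3\in\Q^\times$. The column given by $z^i\phi_\nu$ is said to have {\rm type} $\nu$.
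\end{df}

\begin{prop}\label{size} {\rm (Size)}
There is a constant $c>0$ such that $\log|\Delta_n|\leqslant c\,n\log n$, and such that $v_p(\Delta_n)\log p\geqslant-c\,n\log n$ for every prime $p$.
\end{prop}

For primes $p>4\sqrt n$ we need much more precise bounds. Call a node $j$ {\sl isolated} if no other node is congruent to it modulo $p$. This happens exactly when $p>N+|j|$. Let $s_j\in\{0,1,2\}$ count how many of the two numbers $p/4$, $p/3$ are less than $|j|$. Let $\chi(p)$ be $1$ if $p\in\PP$ and $0$ otherwise, and write $u_+=\max(u,0)$.

\begin{prop}\label{val} {\rm (Valuations)}
Let $n$ be large and $p>4\sqrt n$.
\begin{enumerate}
\item If $p\leqslant N$, then $\displaystyle v_p(\Delta_n)\geqslant-\sum_j(3b_j^2-b_j)+(q-2)h-O(1)$.
\item If $N<p\leqslant\frac54N$, then $\displaystyle v_p(\Delta_n)\geqslant-\sum_j(3b_j^2-b_j)+12(p-N)-O(1)$.
\item If $p>N$, then
$$v_p(\Delta_n)\geqslant\chi(p)\Big(h-\frac p6\Big)_+-\sum_{j\ \mathrm{isolated}}3b_js_j-10(2N-p)_+-18(M+N-p)_+-O(1).$$
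\item If $p>4N$, then $v_p(\Delta_n)\geqslant0$.
\end{enumerate}
\end{prop}

These three propositions are proved in \S\S\ref{zero}--\ref{local}.

\subsection{Deduction of the main theorem}
\begin{proof}[Proof of Theorem \ref{main}]
Put $\eta=8+2\mu$, so that $h=\eta n+2$. Since $\Delta_n$ is a non-zero rational number, Proposition \ref{size} gives
\begin{equation}\label{product}
\sum_pv_p(\Delta_n)\log p=\log|\Delta_n|\leqslant o(n^2).
\end{equation}
We bound the left side from below. By Proposition \ref{size}, the primes $p\leqslant4\sqrt n$ contribute at least $-o(n^2)$. For the other primes we use Proposition \ref{val}: part (1) up to $4n$, part (2) up to $5n$, part (3) up to $6h$, and part (4) beyond. The terms $O(1)$ add up to $O(n)$. By the prime number theorem, the remaining terms other than the one with $\chi(p)$ contribute at least $-(K_1+K_2+K_3+o(1))n^2$, where the $K_i$ are as follows.

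We have $\sum_j(3b_j^2-b_j)=2(2N+1)+8(2M+1)=16(1+\mu)n+10$. So parts (1) and (2) give
$$K_1=5\cdot16(1+\mu)-4(q-2)\eta-\int_4^512(u-4)\,du=80(1+\mu)-4(q-2)\eta-6 .$$
In the sum over isolated nodes, the node $j$ is counted once for $N+|j|<p<4|j|$ and once more for $N+|j|<p<3|j|$. Since $b_j$ is the sum of the indicator functions of $[-N,N]$ and $[-M,M]$, this gives
$$K_2=6J(4)+6J(\mu),\qquad J(m)=\int_0^m\big((3u-4)_++(2u-4)_+\big)\,du .$$
Here $J(3)=31/6$ and $J(4)=44/3$. The last two terms in part (3) give
$$K_3=\int_5^\infty\big(10(8-u)_++18(4+\mu-u)_+\big)\,du=45+9(\mu-1)^2 .$$
Put $K=K_1+K_2+K_3$. Then (\ref{product}) yields
\begin{equation}\label{key}
\sum_{\substack{5n<p\leqslant6h\\p\in\PP}}\Big(h-\frac p6\Big)\log p\leqslant(K+o(1))\,n^2 .
\end{equation}
The same sum taken over all primes in $(5n,6h]$ is $(L+o(1))n^2$, with
$$L=\int_5^{6\eta}\Big(\eta-\frac u6\Big)du=\frac{(6\eta-5)^2}{12}\,.$$
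The numerical values are
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c|c|c|c|c|c}
&\eta&K_1&K_2&K_3&K&L&L-K\\\hline
\text{Case I}&14&314&119&81&514&6241/12&73/12\\
\text{Case II}&16&266&176&126&568&8281/12&1465/12
\end{array}$$
In both cases $L>K$. Subtracting (\ref{key}) from the full sum, and using $h-p/6\leqslant h$, we get
$$\sum_{p\leqslant6h,\ p\notin\PP}\log p\geqslant\Big(\frac{L-K}{\eta}-o(1)\Big)n .$$
This holds for all large $n$, and $6h=6\eta n+12$. Hence the primes outside $\PP$ have lower density at least $(L-K)/6\eta^2$. This number is $73/14112$ in Case I and $1465/18432$ in Case II, and both exceed $1/200$.
\end{proof}

\begin{rem}
\begin{enumerate}
\item The two different multiplicities matter in Case I. With $M=N$ the same computation gives $K=696$ and $L=8281/12<691$, which proves nothing.
\item To reach $Z(7)$ one would add a fourth function and allow multiplicities up to $8$. We have not found parameters for which the resulting inequality is favourable.
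\end{enumerate}
\end{rem}

\part{The Main Proofs}

\section{The functional equation in characteristic $p$}\label{elementary}

\begin{proof}[Proof of Proposition \ref{theta}]
Put $t_1=\lceil p/4\rceil$ and $t_2=\lceil p/3\rceil$, so that $I_p=\{t_1,\dots,t_2-1\}$. Modulo $p$ we have $\{t_1,1-t_1\}=\{\frac14,\frac34\}$ and $\{t_2,1-t_2\}=\{\frac13,\frac23\}$.

(1) The sum defining $\Theta_p(z+1)-\Theta_p(z)$ telescopes to
$$\frac1{z+t_1}+\frac1{z+1-t_1}-\frac1{z+t_2}-\frac1{z+1-t_2}=\delta(z).$$
The second assertion follows by iteration, in the same way as (\ref{psi}) follows from (\ref{fe0}).

(2) We have $\Theta_p(x)=-2\sum_{t\in I_p}(t^{-1}+t^{-3}x^2+t^{-5}x^4+\cdots)$. Let $k\in\{3,5\}$ and $m=p-k$. Then $m$ is even and $2\leqslant m<p-1$, so the Bernoulli polynomial $B_m(X)$ has $p$-integral coefficients. Its symmetry and its distribution relation give
$$2B_m(\tfrac13)=2B_m(\tfrac23)=(3^{1-m}-1)B_m,\qquad 2B_m(\tfrac14)=2B_m(\tfrac34)=(4^{1-m}-2^{1-m})B_m .$$
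Since $1-m\equiv k\pmod{p-1}$ and $m\equiv-k\pmod p$, we obtain in $\F_p$
$$2\sum_{t\in I_p}t^{-k}=2\sum_{t\in I_p}t^{m-1}=\frac{2B_m(t_2)-2B_m(t_1)}{m}=(4^k-3^k-2^k+1)\,Z_p(k).$$
The factor on the right is $30$ for $k=3$ and $750$ for $k=5$.
\end{proof}

\section{Non-vanishing and size of the determinant}\label{zero}

\subsection{A zero estimate}
\begin{lem}\label{shid}
Let $G_0,G_1,G_2\in\Q[z]$ have degree at most $d$ and not all be zero. If the jet of $F=G_0\phi_0+G_1\phi_1+G_2\phi_2$ vanishes, then $d\geqslant h-6$.
\end{lem}
\begin{proof}
Let $\sigma$ act on coefficient vectors in $\Q(z)^3$ by
$$\sigma(g_0,g_1,g_2)=\big(g_0(z+1)+\delta(z)g_2(z+1),\ g_1(z+1),\ g_2(z+1)\big).$$
This is compatible with the shift of germs. Put $g=(G_0,G_1,G_2)$, let $W$ be the $\Q(z)$-span of $g,\sigma g,\sigma^2g$, and let $r=\dim W$. Then $g,\dots,\sigma^{r-1}g$ is a basis of $W$, and $W$ is stable under $\sigma$. We distinguish two cases.

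Suppose first that $(1,0,0)\in W$. Choose a non-zero $r\times r$ minor $\Omega$ of the matrix with rows $g,\dots,\sigma^{r-1}g$. It must involve the column of index $0$, since $(1,0,0)\in W$. By Cramer's rule
$$\Omega\cdot(1,0,0)=\sum_{i<r}C_i\,\sigma^ig,$$
where the $C_i$ are the cofactors of that column, and are therefore polynomials. So $\Omega=\sum_iC_i\,\sigma^iF$ in $\G$. It follows that $\Omega$ vanishes at each integer $j$ to order at least $3\min(b_j,b_{j+1},b_{j+2})$. These orders add up to $3(h-4)$. On the other hand, multiplying $\Omega$ by the denominators of $\delta(z)$ and $\delta(z+1)$ gives a non-zero polynomial of degree at most $3d+8$. Hence $3d+8\geqslant3h-12$, that is, $d\geqslant h-6$.

Suppose now that $(1,0,0)\notin W$. Then $W$ projects injectively to the last two coordinates, and its image is stable under $z\mapsto z+1$. The reduced echelon basis of the image is unique, so it is invariant under $z\mapsto z+1$ and has constant entries. Let $(c_1,c_2)$ be one of its vectors, and let $(f,c_1,c_2)$ be the unique lift to $W$. The lift is fixed by $\sigma$, so
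$$f(z+1)-f(z)+c_2\,\delta(z)=0 .$$
The residues of $f(z+1)-f(z)$ at the points of $-\frac14+\Z$ add up to $0$, while those of $\delta$ add up to $1$. Hence $c_2=0$ and $f$ is constant. It follows that $W$ is spanned by a constant vector $(c,1,0)$, and that $F=G_1\cdot(c+\varpi)$ with $G_1\neq0$. Now $c+\varpi$ has order at most $q$ at $x=0$, so $G_1$ vanishes at each node $j$ to order at least $3b_j-q$. We have $3b_j-q\geqslant b_j$, because $q=2$ in Case I and $b_j=2$ at all nodes in Case II. Thus $d\geqslant h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonzero}]
Order the germs $z^i\phi_\nu$ lexicographically by $(i,\nu)$, and keep those whose jet is not a linear combination of the jets of earlier ones. The germs with zero jet form an ideal. So if $z^i\phi_\nu$ is discarded, then so is $z^{i+1}\phi_\nu$, and the germs kept are those with $i<h_\nu$, for certain $h_\nu$. By Hermite interpolation the jets of the $z^i\phi_0$ already span $\Q^{3h}$. Hence the jets kept form a basis, and $h_0+h_1+h_2=3h$. Lemma \ref{shid}, applied to the relation which discards $z^{h_\nu}\phi_\nu$, gives $h_\nu\geqslant h-6$. The bound $h_\nu\leqslant h+12$ follows.
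\end{proof}

\subsection{Partial fractions}
\begin{proof}[Proof of Proposition \ref{size}]
Put $D(z)=\prod_j(z-j)^{b_j}$, and write $D(j+x)=x^{b_j}U_j(x)$. Then $\prod_jU_j(0)^{b_j}=\pm V^2$. The polynomials of degree less than $H=h+12$ have the basis $(E_\lambda)$ consisting of
$$\frac{D(z)}{(z-k)^b}\quad(|k|\leqslant N,\ 1\leqslant b\leqslant b_k)\qquad\text{and}\qquad z^iD(z)\quad(0\leqslant i<12).$$
Let $T$ be the matrix which expresses the $E_\lambda$ in terms of monomials. Its entries are integers of absolute value at most $e^{O(n\log n)}$.

We claim that $\det T=\pm V$. The $z^iD$ are monic of degrees $h,\dots,H-1$, so it is enough to consider the polynomials of degree less than $h$. Send such a polynomial to its first $b_j$ Taylor coefficients at each node $j$. On the monomials this map has the confluent Vandermonde determinant $\pm V$. On the $D/(z-k)^b$ it is triangular, with determinant $\pm\prod_jU_j(0)^{b_j}=\pm V^2$. This proves the claim.

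For each type $\nu$, express $1,z,\dots,z^{h_\nu-1}$ in terms of the $E_\lambda$, and expand $\D_n$ by the Cauchy--Binet formula. There are $n^{O(1)}$ terms, since $H-h_\nu\leqslant18$. Each term is the product of three minors of $T^{-1}$ and of the determinant of the jets of $3h$ germs $E_\lambda\phi_\nu$.

By Jacobi's identity, each of the three minors is $\pm V^{-1}$ times a minor of $T$ of size at most $18$. The latter is an integer of absolute value at most $e^{O(n\log n)}$.

In the remaining determinant, divide the expansions at the node $j$ by the unit $U_j(x)$, for every $j$. This is a triangular row operation, and it extracts the factor $\prod_jU_j(0)^{3b_j}=\pm V^6$. The new entries are coefficients of degree at most $5$ of the series
$$x^{b_j}\,(E_\lambda/D)(j+x)\cdot(\phi_\nu)_j(x),$$
where $(E_\lambda/D)(j+x)$ is $(j-k+x)^{-b}$ or $(j+x)^i$. By (\ref{psi}), these entries have absolute value at most $n^{O(1)}$, and their denominators divide $a\cdot\lcm(1,\dots,4N)^{13}$. In particular each entry satisfies $v_p(\,\cdot\,)\log p\geqslant-O(\log n)$.

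The powers of $V$ combine to $V^3$. So $\Delta_n$ is a sum of $n^{O(1)}$ terms, each of which is an integer of absolute value at most $e^{O(n\log n)}$ times a determinant of size $3h$ with entries as above. Both assertions follow.
\end{proof}

\section{The valuations of the determinant}\label{local}

Throughout this section $p>4\sqrt n$, with $n$ so large that $p\geqslant7$ and $p\nmid a$. We write $v=v_p$ and $\OO=\Z_{(p)}$. Since $p^2>4N$, each $r$ occurring in (\ref{psi}) at a node has $v(r)\in\{0,1\}$, and the same is true of the difference of two distinct nodes.

\subsection{Reduction to residue classes}
A {\sl cluster} is a non-empty set $C$ consisting of all the nodes in one residue class modulo $p$. Put
$$b_C=\sum_{j\in C}b_j,\qquad w_C=\sum_{j<k\text{ in }C}b_jb_k,\qquad\text{so that}\qquad v(V)=\sum_Cw_C .$$
Group the rows of $\D_n$ according to the clusters, and apply Laplace's expansion. Each term is obtained by distributing the columns among the clusters, with $3b_C$ columns for $C$, and it equals $\pm\prod_C\D_C$, where $\D_C$ is the corresponding minor. So any lower bound for
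\begin{equation}\label{laplace}
\sum_C\big(v(\D_C)-3w_C\big)
\end{equation}
which is valid for all terms is a lower bound for $v(\Delta_n)$.

For a germ $F$, let $\ord_CF$ be the infimum of the valuations of the coefficients of the series $F_j(py)\in\Q[[y]]$, for $j\in C$. We have $\ord_C(FG)\geqslant\ord_CF+\ord_CG$. If $c$ is an integer in the residue class of $C$, then
\begin{equation}\label{orders}
\ord_C(z-c)\geqslant1,\qquad\ord_C\phi_0=0,\qquad\ord_C\phi_1\geqslant q,\qquad\ord_C\phi_2\geqslant-1 .
\end{equation}

\begin{lem}\label{cluster}
Let $f_{\nu,i}$ $(\nu=0,1,2;\ i\geqslant0)$ be germs with
$$\ord_Cf_{0,i}\geqslant i,\qquad\ord_Cf_{1,i}\geqslant i+q,\qquad\ord_Cf_{2,i}\geqslant i-1 .$$
Choose $3b_C$ of them, $r_\nu$ having first index $\nu$, and let $E$ be the determinant of their jets at the nodes of $C$. Then
\begin{align}
v(E)-3w_C&\geqslant(q-1)r_1-r_2-\sum_{j\in C}(3b_j^2-b_j),\label{first}\\
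v(E)-3w_C&\geqslant r_2-4-\sum_{j\in C}3b_j^2 .\label{second}
\end{align}
\end{lem}
\begin{proof}
We may assume that no germ is repeated. Multiply the row which contains the coefficients of $x^l$ at $j$ by $p^l$. The column of $f_{\nu,i}$ then has valuation at least $\ord_Cf_{\nu,i}$. Hence
$$v(E)\geqslant-\sum_{j\in C}\binom{3b_j}2+\sum_\nu\binom{r_\nu}2+qr_1-r_2 .$$
Put $y_\nu=r_\nu-b_C$, so that $y_0+y_1+y_2=0$, and put $Y=\frac12(y_0^2+y_1^2+y_2^2)$. We have
$$\sum_\nu\binom{r_\nu}2=3\binom{b_C}2+Y,\qquad\binom{b_C}2=\sum_{j\in C}\binom{b_j}2+w_C,\qquad\binom{3b}2-3\binom b2=3b^2 .$$
Therefore
$$v(E)-3w_C\geqslant-\sum_{j\in C}3b_j^2+Y+qr_1-r_2 .$$
The $y_\nu$ are integers with sum $0$, so $Y\geqslant\frac12(|y_0|+|y_1|+|y_2|)\geqslant|y_1|$. Thus $Y+r_1\geqslant b_C$, which gives (\ref{first}). For (\ref{second}) we use $q\geqslant2$ and
$$Y+2r_1-2r_2=\tfrac12\big(y_0^2+(y_1+2)^2+(y_2-2)^2\big)-4\geqslant-4.\qedhere$$
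\end{proof}

\subsection{The bounds which do not use the relation}
\begin{proof}[Proof of Proposition \ref{val}, parts (1), (2) and (4)]
Fix a term of Laplace's expansion, and let $r_\nu(C)$ be the number of columns of type $\nu$ given to $C$. Thus $\sum_Cr_\nu(C)=h_\nu=h+O(1)$.

Each germ $z^i\phi_\nu$ is a $\Z$-linear combination of the germs $f_{\nu,i'}=(z-c)^{i'}\phi_\nu$ with the same $\nu$. By (\ref{orders}) and multilinearity, $\D_C$ satisfies (\ref{first}) with $r_\nu=r_\nu(C)$. Summing over $C$ gives part (1).

Let $N<p\leqslant\frac54N$. The isolated nodes are those with $|j|<p-N$, and there are $2(p-N)-1$ of them. Each satisfies $|j|<N/4$, so it has $b_j=2$, and all entries in its six rows lie in $\OO$. The columns of type $1$ vanish in two of these rows, because $x^2$ divides $\varpi$. So for $C=\{j\}$, either $\D_C=0$ or $r_1(C)\leqslant4$, and in both cases
$$v(\D_C)\geqslant r_1(C)-r_2(C)-4=r_1(C)-r_2(C)-(3b_j^2-b_j)+6 .$$
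For the other clusters we use (\ref{first}) with $q-1$ replaced by $1$. Summing over $C$ gives part (2).

Finally, if $p>4N$, then all entries of $\D_n$ lie in $\OO$ and $p\nmid V$. This is part (4).
\end{proof}

\subsection{The bound which uses the relation}
\begin{proof}[Proof of Proposition \ref{val}, part (3)]
As $p>N$, every cluster is an isolated node or a pair of nodes. The argument has three steps:
\begin{itemize}
\item[(i)] use $\Theta_p$ to replace about $h-p/6$ columns by new ones, which we call {\sl marked};
\item[(ii)] show that each marked column gains a factor $p$ at an isolated node;
\item[(iii)] show the same at a pair.
\end{itemize}

\noindent{\it First step}: {\sl the marked columns}.
Define polynomials in $\Z[z]$ by
$$S(z)=\prod_{t\in I_p}(z^2-t^2),\qquad R(z)=S(z)\sum_{t\in I_p}\Big(\frac1{z-t}-\frac1{z+t}\Big).$$
Then $\deg R<\deg S\leqslant p/6+2$, the roots of $S$ are distinct modulo $p$, and $R=S\,\Theta_p$ in $\F_p[z]$.

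If $p\notin\PP$, or if $\deg S\geqslant h-6$, we mark no column. Otherwise we take $\kappa,\xi$ from Lemma \ref{relation} and put
$$\Xi=S\cdot(\kappa+\xi\phi_1+\phi_2)-R\in\G .$$
For $0\leqslant i<h-6-\deg S$, we replace the column of $z^{i+\deg S}\phi_2$ by the jet of $z^i\Xi$, and we mark it. Since $S$ is monic and every $h_\nu$ is at least $h-6$, this is a unipotent column operation. It does not change $\D_n$. In all cases the number of marked columns is at least $\chi(p)(h-p/6)_+-8$.

Apply Laplace's expansion to the new matrix. Fix a term, and let $m_C$ be the number of marked columns given to $C$.

\medskip
\noindent{\it Second step}: {\sl for an isolated node $C=\{j\}$ one has $v(\D_C)\geqslant m_C-3b_js_j$}.

We have $p>N+|j|\geqslant2|j|$. So the only terms of (\ref{psi}) with $v(r)>0$ are those with $r=p/4$ or $r=p/3$, and there are $s_j$ of them. Let $u(x)$ be the product of their denominators $r\pm x$. Multiply the expansions at $j$ of all columns by $u(x)$. This is a triangular row operation, which multiplies $\D_C$ by $u(0)^{3b_j}$, a number of valuation $3b_js_j$.

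After this operation all entries lie in $\OO$. Moreover $u\,\psi_j\in\OO[[x]]$ reduces modulo $p$ to $\bar u\,\bar\psi_j$, where $\bar u$ is the reduction of $u$. If there are marked columns, Lemma \ref{relation} therefore gives
$$u(x)\,\Xi_j(x)\equiv\bar u(x)\big(S(j+x)\,\Theta_p(j+x)-R(j+x)\big)=0\pmod{(p,\,x^6)}.$$
Since $3b_j\leqslant6$, every marked column is now divisible by $p$. This proves the assertion.

\medskip
\noindent{\it Third step}: {\sl for a pair $C=\{j,k\}$ one has $v(\D_C)-3w_C\geqslant m_C-3b_j^2-3b_k^2-4$}.

If $m_C=0$, it is enough to note the following. When no column at all is marked, we may apply (\ref{second}) with $f_{\nu,i}=(z-c)^i\phi_\nu$. So we assume from now on that marked columns exist, and we treat any $m_C\geqslant0$.

Let $c$ be an integer in the residue class of $C$. If $S$ has a root in this class, we take $c$ to be that root. Put $f_{0,i}=(z-c)^i$ and $f_{1,i}=(z-c)^i\phi_1$. We shall choose germs $f_{2,i}$ with $\ord_Cf_{2,i}\geqslant i-1$ such that, for jets at the nodes of $C$,
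\begin{itemize}
\item[(a)] every marked column is an $\OO$-linear combination of the $f_{2,i}$ alone;
\item[(b)] every column is an $\OO$-linear combination of the $f_{\nu,i}$.
\end{itemize}
We use the fact that a polynomial in $\Z[z]$ whose value at $c$ is prime to $p$ is invertible in the local ring $\OO[z]/\big((z-j)^{3b_j}(z-k)^{3b_k}\big)$. So on jets at $C$, its inverse acts as a polynomial in $\OO[z]$.

If $p\nmid S(c)$, we take $f_{2,i}=(z-c)^i\,\Xi$. By (\ref{orders}) we have $\ord_C\Xi\geqslant-1$. Property (a) is clear, and (b) follows from
$$\phi_2=S^{-1}(\Xi+R)-\kappa-\xi\phi_1 .$$

Otherwise $S=(z-c)S_1$ with $p\nmid S_1(c)$, and then $\ord_C\Xi\geqslant0$. We take $f_{2,0}=\phi_2$, and $f_{2,i}=(z-c)^{i-1}\,\Xi$ for $i\geqslant1$. Property (a) is again clear, and (b) follows from
$$(z-c)\phi_2=S_1^{-1}(\Xi+R)-(z-c)(\kappa+\xi\phi_1).$$

By multilinearity, $\D_C$ is an $\OO$-linear combination of determinants $E$ as in Lemma \ref{cluster}. By (a), each of them has $r_2\geqslant m_C$. The assertion now follows from (\ref{second}).

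\medskip
It remains to add up. For a pair, $3b_j^2+3b_k^2+4$ equals $10$ plus $9$ for each of its nodes in $[-M,M]$. The nodes which lie in pairs are those with $|j|\geqslant p-N$. So there are $(2N-p+1)_+$ pairs, and $2(M+N-p+1)_+$ of their nodes lie in $[-M,M]$. Finally, $\sum_Cm_C$ is the total number of marked columns. Inserting the second and third steps into (\ref{laplace}) gives part (3). This completes the proof of Proposition \ref{val}, and hence of Theorem \ref{main}.
\end{proof}

\end{document}
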